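\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{remark}{Remark}
\newtheorem*{notation}{Notation}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Monodromy of Cyclic Covers]{Monodromy of Cyclic Covers Branched along Smooth Hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the universal family of cyclic covers of $\PP^N$ branched along a smooth hypersurface has arithmetic monodromy, for every $N\geq 2$ and all degrees. For branch divisors of degree at least five, $\PP^N$ may be replaced by any smooth projective variety of dimension at least two. In that range we also determine the vanishing cycles, and with them the monodromy group. This extends the theorems of Beauville, Ebeling and Janssen to Hermitian lattices over cyclic group rings.
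\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Griffiths and Schmid \cite{GS} asked whether the monodromy group of a family of projective manifolds is {\it arithmetic}, that is, of finite index in the integral points of its Zariski closure. For the universal family of smooth hypersurfaces, Beauville \cite{Be} showed that it is, and computed the group, using theorems of Ebeling \cite{Eb} and Janssen \cite{Ja} on vanishing lattices. For cyclic covers of the line the answer depends on the parameters. Deligne and Mostow \cite{DM} found non-arithmetic examples, while Venkataramana \cite{Ve1,Ve2} proved arithmeticity for totally ramified covers with more than twice as many branch points as sheets.

We consider the cyclic covers of higher dimension, whose monodromy was studied by Carlson and Toledo \cite{CT}. Let $k\geq2$ divide $d$. A form $\sigma$ of degree $d$ which defines a smooth hypersurface in $\PP^N$ determines a smooth $k$-fold cover
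\[Y:\quad y^k=\sigma(x_0,\dots,x_N).\]
Let $t$ be the deck transformation $y\mapsto e^{2\pi i/k}y$. The {\it primitive lattice} is the kernel of $H_N(Y,\Z)\to H_N(\PP^N,\Z)$, taken modulo torsion. The fundamental group of the space of all such $\sigma$ acts on it.

\begin{theorem}\label{projective}
For all $N\geq2$ and all $k\mid d$, the monodromy group has finite index in the group of automorphisms of the primitive lattice which commute with $t$ and preserve the intersection form.
\end{theorem}

\begin{remark}
Carlson and Toledo proved Zariski density results for these groups. They also observed that Beauville's argument gives a lattice for double covers, where the group is orthogonal or symplectic. For $k\geq3$, unitary groups over cyclotomic fields appear. As far as we know, the theorem was then known only in four cases. Three of them give ball quotients: $(N,d,k)=(2,4,4)$ (Kond\=o \cite{Ko}), $(3,3,3)$ (Allcock, Carlson and Toledo \cite{ACT1}), and $(4,3,3)$ (\cite{ACT2}, and Looijenga and Swierstra \cite{LS}). In the fourth, $(2,3,3)$, the group is finite. It was computed by Medrano Mart\'in del Campo, who also states the general problem of determining the monodromy of these families \cite[Remark 1.2]{Me}. The same representations occur in recent work of Salter \cite{Sa} and Looijenga \cite{Lo}.
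\end{remark}

\subsection{The vanishing lattice}

More generally, let $X$ be a smooth connected complex projective variety of dimension $N\geq2$, and $L$ a very ample line bundle. Let $S\subset H^0(X,L^d)$ be the set of sections with smooth zero divisor. Each $\sigma\in S$ gives a cover $Y=\{y\in L^{d/k}:y^k=\sigma\}$ of $X$. We have
\[H_N(Y,\Q)=H_N(X,\Q)\oplus V,\]
where $V$ is the kernel of $1+t+\dots+t^{k-1}$. The group $\pi_1(S)$ acts trivially on the first summand. We denote its image in $GL(V)$ by $\Gamma$.

When the branch divisor acquires a node, an $N$-disc with boundary on the divisor shrinks to a point. A lift of this disc to $Y$ and its translate by $t$ together form a sphere, whose class in $V$ we call a {\it vanishing cycle}. Let $\Delta$ be the set of all vanishing cycles, and $M$ the group which they generate. We will see that $M$ is a lattice in $V$. It is a module over
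\[R=\Z[t]/(1+t+\dots+t^{k-1}),\]
a ring with the involution $\bar t=t^{-1}$. Put $\la=(-1)^Nt$ and
\begin{equation}\label{form}
\ip xy=\eta\,(1-t^{-1})^{-1}\sum_{j=0}^{k-1}(x\cdot t^jy)\,t^j .
\end{equation}
The sign $\eta$ depends only on $N$, and is fixed in (\ref{pham}) below. The coefficients $x\cdot t^jy$ add up to zero, so this form takes values in $R$ on $M$. It satisfies $\ip yx=-\la\overline{\ip xy}$. Its isometry group $U(M)$ consists of the automorphisms of $M$ which commute with $t$ and preserve the intersection form.

A vector $\rho\in M$ is a {\it root} if $\ip\rho\rho=1-\la$ and $\ip M\rho=R$. It defines the {\it reflection}
\[T_\rho(x)=x-\ip x\rho\rho,\]
which is an isometry with $T_\rho(\rho)=\la\rho$.

Let $\Lambda=\{b+\la\bar b:b\in R\}$. Following Wall \cite{Wa}, a {\it quadratic form} on $M$ is a map $Q:M\to R/\Lambda$ such that
\[Q(x+y)=Q(x)+Q(y)+\ip xy,\qquad Q(rx)=r\bar r\,Q(x),\]
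and $\ip xx=a-\la\bar a$ for all $a\in Q(x)$.

\subsection{Statement of results}

We assume that
\begin{equation}\label{range}
d\geq5,\qquad\text{or}\qquad d=4,\ N\geq3,\qquad\text{or}\qquad d=3,\ N\geq5.
\end{equation}

\begin{theorem}\label{main}
Under the assumption (\ref{range}), the group $\Gamma$ has finite index in $U(M)$, for every $X$, every $L$ and every $k\mid d$.
\end{theorem}

\begin{theorem}\label{exact}
Assume (\ref{range}).

{\rm[1]} If $N$ is even or $k$ is odd, then the vanishing cycles are exactly the roots of $M$. Thus $\Gamma$ is the subgroup of $U(M)$ generated by the reflections in all roots, and it is transitive on the roots.

{\rm[2]} If $N$ is odd and $k$ is even, the same holds unless $M$ carries a quadratic form $Q$ which equals $1$ on $\Delta$. In that case it holds for the roots with $Q=1$.

{\rm[3]} If $X=\PP^N$ and $L=\mathcal O(1)$, then $M$ is the primitive lattice.
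\end{theorem}

We do not give a geometric criterion for the existence of $Q$ in part [2].

\subsection{Description of the proof}

The main idea comes from Venkataramana's work on the Burau representation \cite{Ve1}. If some vanishing cycles span a {\it degenerate} subspace, their reflections generate unipotent elements. If one can spread these over an entire unipotent radical, then arithmeticity follows from the theorems on unipotent generators of higher rank lattices.

In \cite{Ve1} the degenerate configuration is a chain, whose length grows with the order of the root of unity. Chains of the length needed there do not always exist for us. For plane quintics with $k=5$, the theorem of \cite{Ve1} would require a chain of length $20$ in a space of dimension $13$. We use instead a closed cycle of five or six vanishing cycles, which is degenerate for all values of $\la$ at once, together with a further vanishing cycle which pairs to $1$ with its null vector. This configuration gives unipotent elements over $R$ and over every quotient of $R$. Chains are needed only for the eigenvalues of $t$ of order $3$, $4$ and $6$.

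For Theorem \ref{exact} we use the congruence subgroup property to pass to finite quotients of $R$, where the same unipotent elements move any root to a standard one. The use of the congruence subgroup property for reflection groups goes back to Kneser \cite{Kn}, and that of Eichler transformations for vanishing lattices to Ebeling \cite{Eb}.

\subsection{Organisation of the paper}

Section \ref{alg} recalls two theorems on arithmetic groups, and Section \ref{unitary} deduces a criterion for unitary groups. Section \ref{systems} constructs unipotent elements from cycles and chains. In Section \ref{geometry} we find these configurations in the homology of $Y$. Theorems \ref{projective} and \ref{main} are proved in Section \ref{proofs}, and Theorem \ref{exact} in Sections \ref{finite} and \ref{proofexact}.

\section{Algebraic groups}\label{alg}

Let $G$ be an absolutely almost simple group over a number field $K$. In this section we assume that $G$ is $K$-isotropic and of {\it higher rank}, which means that the sum of its ranks over the archimedean completions of $K$ is at least two.

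\begin{theorem}\label{generators}
Let $\Gamma_1$ be an arithmetic subgroup of $G(K)$.

{\rm[1]} Let $U^+$ and $U^-$ be the unipotent radicals of two opposite proper parabolic $K$-subgroups. A subgroup of $\Gamma_1$ which contains arithmetic subgroups of both $U^+$ and $U^-$ has finite index.

{\rm[2]} An infinite normal subgroup of $\Gamma_1$ has finite index.
\end{theorem}

Part [1] is due to Vaserstein \cite{Va} for $SL_2$. The general case, which builds on work of Tits and Vaserstein, is due to Raghunathan \cite{Ra2} and Venkataramana \cite{Ve3}; see \cite[\S2]{Ve1} for parabolic subgroups which are not minimal. Part [2] is the normal subgroup theorem of Margulis \cite{Ma}.

\begin{theorem}\label{csp}
Suppose that $G$ is simply connected, and that $K$ has a real place at which the group of real points of $G$ is not topologically simply connected. Then every arithmetic subgroup of $G(K)$ contains a congruence subgroup.
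\end{theorem}

The congruence kernel is central by Raghunathan \cite{Ra1}. It is then dual to the metaplectic kernel, which is trivial by Prasad and Rapinchuk \cite{PR1}. See \cite[Theorems 2 and 3]{PR2}.

\section{Unitary groups}\label{unitary}

\begin{notation}
Let $A$ be a commutative ring with an involution, and let $\la\in A$ satisfy $\la\bar\la=1$. By a {\it form} on an $A$-module we mean an $A$-valued pairing which is linear in the first variable and satisfies $\ip yx=-\la\overline{\ip xy}$. Roots, reflections, the group $\Lambda\subset A$ and quadratic forms are defined as in the introduction.
\end{notation}

\subsection{Eichler transformations}

Suppose that $\ip uu=\ip wu=0$ and $a-\la\bar a=\ip ww$. Put
\[E(u,w,a)x=x+\ip xu\,w+\la^{-1}\big(\ip xw+a\ip xu\big)u .\]
Expanding shows that this is an isometry, and that
\begin{align}
E(u,w,a)E(u,w',a')&=E(u,w+w',a+a'+\ip{w'}w),\label{law}\\
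gE(u,w,a)g^{-1}&=E(gu,gw,a)\label{conj}
\end{align}
for every isometry $g$. By (\ref{law}), the commutator of $E(u,w,a)$ and $E(u,w',a')$ is $E(u,0,b+\la\bar b)$, where $b=\ip{w'}w$.

\subsection{A criterion for arithmeticity}

Now let $\la\neq\pm1$ be a root of unity, $F=\Q(\la)$, and $K$ the maximal real subfield of $F$. Let $V$ be an $F$-space of dimension at least three with a non-degenerate form. The form $(1-\la)^{-1}\ip xy$ is Hermitian. Let $G=SU(V)$, a group over $K$. For a non-degenerate subspace $W$, we regard $SU(W)$ as acting trivially on $W^\perp$.

For a totally isotropic subspace $I$, let $Z(I)$ be the group of isometries $g$ with $(g-1)V\subset I$. For an isotropic vector $v\neq0$, the elements $E(v,w,a)$ form the unipotent radical $U_v$ of the stabiliser of the line $Fv$. The homomorphism
\[U_v(K)\to v^\perp/Fv,\qquad E(v,w,a)\mapsto w,\]
is onto, with kernel $Z(Fv)$.

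\begin{proposition}\label{criterion}
Let $\Gamma$ be a subgroup of an arithmetic subgroup of $G(K)$, Zariski dense in the $K$-group $G$. Suppose that $\Gamma$ contains an arithmetic subgroup of $Z(I)$, where either $\dim I=2$, or $\dim I=1$ and $K\neq\Q$. Then $G$ has higher rank and $\Gamma$ is arithmetic.
\end{proposition}

Arguments of the same kind occur in \cite{Ve4} and, with units, in \cite{SV}.

\begin{proof}
The sum of the real ranks of $G$ is at least $[K:\Q]\dim I\geq2$. Let $\Omega$ be the non-empty Zariski open set of $g\in G$ for which $I$ and $gI$ are perfectly paired, and put $W_g=I\oplus gI$. The groups $Z(I)$ and $Z(gI)$ are opposite unipotent radicals in $SU(W_g)$, which also has higher rank. By Theorem \ref{generators}, $\Gamma$ contains an arithmetic subgroup of $SU(W_g)$ for every $g\in\Gamma\cap\Omega$.

Fix $0\neq v\in I$ and $g_0\in\Gamma\cap\Omega$. Let $B\subset v^\perp/Fv$ be the $\Q$-span of the image of $\Gamma\cap U_v$. It suffices to prove that $B=v^\perp/Fv$. For then $\Gamma$ contains an arithmetic subgroup of $U_v$. Conjugating by some $g\in\Gamma$ with $\ip{gv}v\neq0$ gives the same for an opposite radical, and Theorem \ref{generators} applies.

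\smallskip
Case 1: $I=Fv\oplus Fu$. For $g\in\Omega(K)$, the line $v^\perp\cap gI$ is spanned by
\[y_g=\ip{gu}v\,gv-\ip{gv}v\,gu .\]
Let $B_0$ be the $F$-span of $I$ and the vectors $y_g$ with $g\in\Gamma\cap\Omega$. By the first paragraph, $B\supset B_0/Fv$. By density, $y_g\in B_0$ for all $g\in\Omega(K)$.

Put $y=y_{g_0}$. Since $y$ is not orthogonal to $I$, we have $\ip yu\neq0$. For $w\in W_{g_0}^\perp$, the element $n=E(u,w,\frac12\ip ww)$ fixes $I$ pointwise. Hence $B_0$ contains
\[y_{ng_0}=ny\equiv y+\ip yu\,w\pmod I .\]
So $B_0\supset I\oplus Fy\oplus W_{g_0}^\perp=v^\perp$.

\smallskip
Case 2: $I=Fv$ and $K\neq\Q$. Identify $v^\perp/Fv$ with $W_{g_0}^\perp$. Let $\theta$ be a unit of $O_K$. For $g\in\Gamma\cap\Omega$, let $\tau_g\in SU(W_g)$ multiply $v$ by $\theta$ and $gv$ by $\theta^{-1}$. Some power $\tau_g^s$ with $s\geq1$ lies in $\Gamma$. Conjugation by it acts on $v^\perp/Fv$ as the scalar $\theta^s$. So the subfield $\{x\in K:xB\subset B\}$ contains a power of every unit. Since $K$ is totally real, Dirichlet's theorem shows that this subfield is $K$.

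Now take $\theta$ of infinite order. For $g\in\Omega(K)$, there is a unique $n_g\in U_v(K)$ which carries the line $Fg_0v$ to $Fgv$. Its image $w_g$ is the component of $gv/\ip{gv}v$ in $W_{g_0}^\perp$. If $g\in\Gamma\cap\Omega$ and $s$ is sufficiently divisible, then $\Gamma\cap U_v$ contains
\[\tau_g^s\tau_{g_0}^{-s}=n_g\tau_{g_0}^sn_g^{-1}\tau_{g_0}^{-s},\]
whose image is $(1-\theta^s)w_g$. Thus $w_g\in B$. The map $g\mapsto w_g$ is a $K$-morphism and $B$ is a $K$-subspace, so by density $w_g\in B$ for all $g\in\Omega(K)$. Taking $g\in U_v(K)g_0$ gives $B=W_{g_0}^\perp$.
\end{proof}

\section{Vanishing systems}\label{systems}

In this section the ring $A$ is generated by $\la$ and $\la^{-1}$.

\begin{defn}
A {\it vanishing system} is an $A$-module $M$ with a form, together with a generating set $\Delta$, such that $\ip\delta\delta=1-\la$ for all $\delta\in\Delta$, and $\Delta$ is a single orbit of the group $\Gamma$ generated by the $T_\delta$.
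\end{defn}

Suppose that $\ip aa=\ip bb=1-\la$ and $\ip ab=-1$. Then $\ip ba=\la$, and
\begin{equation}\label{pair}
T_ba=a+b,\qquad T_aT_ba=b,\qquad T_bT_ab=-\la a .
\end{equation}
In particular, the orbit of $a$ under $T_a$ and $T_b$ contains all the $\pm\la^ja$.

\subsection{Constructing unipotent elements from a cycle}

\begin{defn}
A {\it tailed cycle} consists of elements $c_i\in\Delta$, indexed by $\Z/\ell\Z$ with $\ell\geq5$, and an element $z\in\Delta$, such that
\[\ip{c_i}{c_{i+1}}=-1,\qquad \ip{c_i}{c_j}=0\quad(j\neq i,i\pm1),\qquad \ip zv=1,\]
where $v=\sum c_i$.
\end{defn}

We have $\ip v{c_i}=-1+(1-\la)+\la=0$, and so $\ip vv=0$. Let $P(v)$ be the set of $w\in v^\perp$ such that, for every $r\in A$, the group $\Gamma$ contains $E(v,rw,a)$ for some $a$. By (\ref{law}) it is a submodule. It contains $v$, since $E(v,rv,-\la r-\bar r)$ is the identity.

\begin{lemma}\label{cycle}
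Suppose that $\Delta$ contains a tailed cycle.

{\rm[1]} If $y\in\Delta\cap v^\perp$ and $w\in P(v)$, then $\ip wy\,y\in P(v)$.

{\rm[2]} Every $c_i$ lies in $P(v)$.

{\rm[3]} The group $\Gamma$ contains $E(v,0,a)$ for all $a\in\Lambda$.
\end{lemma}

\begin{proof}
In [1], the reflection $T_y$ fixes $v$, so by (\ref{conj}) it preserves $P(v)$. Thus $w-T_yw\in P(v)$.

By (\ref{pair}), the set $\Delta$ contains $T_{c_{\ell-1}}\cdots T_{c_2}c_1=v-c_0$. For any $x$ we compute
\[T_{c_0}^{-1}T_{v-c_0}x=x+\la^{-1}\ip xv\,c_0+\big(\ip x{c_0}-\ip xv\big)v .\]
Therefore $E(v,\la^{-1}c_0,-\la)\in\Gamma$. Conjugating by powers of $T_{c_0}$ gives $E(v,\la^jc_0,-\la)\in\Gamma$ for all $j$. The $\la^j$ generate $A$ additively, so $c_0\in P(v)$. Now [1] gives [2].

The commutator of $E(v,c_1,a)$ and $E(v,-bc_0,a')$ is $E(v,0,b+\la\bar b)$. This proves [3].
\end{proof}

\subsection{Chains and the Burau representation}

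Elements $\delta_1,\dots,\delta_n$ of $\Delta$ form a {\it chain} if $\ip{\delta_i}{\delta_{i+1}}=-1$ and $\ip{\delta_i}{\delta_j}=0$ for $|i-j|\geq2$. In the next two statements, $\la\neq\pm1$ is a root of unity, $A=\Z[\la]$, and $M$ is a lattice in a non-degenerate space $V$ over $\Q(\la)$.

\begin{lemma}\label{chain}
Let $m$ be the order of $-\la$. If $\Delta$ contains a chain of length $2m$, then $\Gamma$ contains an arithmetic subgroup of $Z(I)$ for some totally isotropic plane $I$.
\end{lemma}

\begin{proof}
Put $q=-\la$ and $e_j=\delta_{2m+1-j}$. The Gram determinant of $n$ consecutive $e_j$ is $1+q+\dots+q^n$. So the $e_j$ are a basis of a non-degenerate subspace $W$. The spans of $e_1,\dots,e_{m-1}$ and of $e_{m+1},\dots,e_{2m-1}$ are degenerate and orthogonal to each other. Hence $W$ contains a totally isotropic plane $I$.

The reflection in $e_j$ sends $e_{j-1},e_j,e_{j+1}$ to $e_{j-1}+qe_j$, $-qe_j$, $e_{j+1}+e_j$. It fixes the other $e_i$ and the space $W^\perp$. This is the reduced Burau representation of degree $2m$ at a primitive $m$-th root of unity. By \cite[Theorem 2]{Ve1}, when $m\geq3$ and the degree is at least $2m$, the image of that representation has finite index in the integral unitary group. Since $Z(I)\subset SU(W)$, the lemma follows.
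\end{proof}

\subsection{Known results}

\begin{theorem}[Carlson and Toledo]\label{dense}
If $\dim V\geq2$ and $\Gamma$ is infinite, then $\Gamma\cap SU(V)$ is Zariski dense in $SU(V)$.
\end{theorem}

The statement in \cite[\S7]{CT} concerns a group generated by complex reflections of finite order greater than two, in a single orbit of vectors which spans a Hermitian space of signature $(p,q)$. Such a group is finite or has Zariski dense image in $PU(p,q)$. We apply this at one real place of $K$. The determinants of elements of $\Gamma$ are powers of $\la$, so $\Gamma\cap SU(V)$ has finite index in $\Gamma$.

\begin{theorem}[Janssen \cite{Ja}, Ebeling \cite{Eb}; see also \cite{Be}]\label{ej}
Let $A=\Z$, and let $M$ be a non-degenerate lattice. Suppose that two elements of $\Delta$ have product $-1$.

{\rm[1]} If $\la=1$, then $\Gamma$ has finite index in $Sp(M)$.

{\rm[2]} Let $\la=-1$. Suppose that $\Delta$ contains twelve vectors with the Gram matrix of a distinguished basis of the symmetric Milnor lattice of $x_1^4+x_2^5$ or of $x_1^3+x_2^3+x_3^4$, normalised to have diagonal entries $2$. Then $M$ has Witt index at least two, and $\Gamma$ has finite index in $O(M)$.
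\end{theorem}

The singularities in [2] are the exceptional unimodal singularities $W_{12}$ and $U_{12}$. The hypothesis makes $(M,\Delta)$ complete in Ebeling's sense.

\section{The vanishing cycles of a cyclic cover}\label{geometry}

We return to the notation of the introduction.

\subsection{Pham's formulae}

Consider the Milnor fibre of $\sum_{i=1}^Nx_i^{a_i}-y^k$. Let $A_i$ be the automorphism which multiplies $x_i$ by $e^{-2\pi\sqrt{-1}/a_i}$, and let $\mu$ be the group generated by $t$ and the $A_i$. Pham \cite{Ph} showed that the $N$-th homology is generated over $\Z[\mu]$ by a sphere $\delta_0$, which is a join of $N+1$ pairs of consecutive roots of unity, and that
\begin{equation}\label{pham}
\sum_{g\in\mu}(\delta_0\cdot g\delta_0)\,g=\eta\,(1-t^{-1})\Big(\prod_i(1-A_i)-\la\prod_i(1-A_i^{-1})\Big),
\end{equation}
where $\eta=\pm1$ depends only on $N$.

The case where all $a_i=2$ is that of a node of the branch divisor. It shows that $\ip\delta\delta=1-\la$ for $\delta\in\Delta$. The monodromy around such a degeneration is the product, in a suitable order, of the ordinary Picard--Lefschetz transformations in $\delta,t\delta,\dots,t^{k-2}\delta$. It equals $T_\delta^{\pm1}$. This is the generalised Picard--Lefschetz formula of \cite{Ph}; compare \cite[\S6]{CT} and \cite[\S4]{Sa}.

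The complement of $S$ in $H^0(X,L^d)$ is an irreducible hypersurface, whose general point defines a divisor with a single node. So $\pi_1(S)$ is generated by meridians, and these are all conjugate. It follows that $\Gamma$ is generated by the $T_\delta$ with $\delta\in\Delta$, and that
\begin{equation}\label{orbit}
\Delta=\{\pm\la^j\gamma\delta:j\in\Z,\ \gamma\in\Gamma\}\quad\text{for any }\delta\in\Delta .
\end{equation}
The loop $e^{i\theta}\sigma$ has monodromy $t$. Since $\Gamma$ acts trivially on $V/\Q M$ and $t-1$ is invertible on $V$, we get $\Q M=V$. The form (\ref{form}) is non-degenerate on $V$ by Poincar\'e duality.

\subsection{Local configurations}

For $J\subset\{1,\dots,r\}$, let $1_J$ denote the indicator vector of $J$.

\begin{lemma}\label{local}
Let $f(x_1,\dots,x_N)$ be a polynomial of degree at most $d$. Suppose that its germ at the origin is equivalent to $\sum_{i\leq r}x_i^{a_i}+\sum_{i>r}x_i^2$, with $a_i\geq3$. Then $\Delta$ contains elements $\delta_\alpha$, indexed by $\alpha\in\prod_{i\leq r}\Z/a_i\Z$, such that for $\alpha\neq\beta$
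\[\ip{\delta_\alpha}{\delta_\beta}=\begin{cases}(-1)^{|J|}&\text{if }\beta-\alpha=1_J,\\ -\la(-1)^{|J|}&\text{if }\alpha-\beta=1_J,\\ 0&\text{if neither difference is of this form.}\end{cases}\]
\end{lemma}

\begin{proof}
Choose sections $s_0,\dots,s_N$ of $L$ such that the $x_i=s_i/s_0$ are local coordinates centred at a point of $X$. Then $s_0^df$ is a global section of $L^d$. Fix a Milnor ball $B$ for $f$, and let $\sigma$ be a general section very close to $s_0^df$. The sections whose divisors have anything worse than one node form a set of codimension at least two. So the line $\{\sigma-cs_0^d\}$ avoids this set.

On $B$, the function $\sigma/s_0^d$ is a Morsification of $f$. For a small base value of $c$, the part of $Y$ over $B$ is a Milnor fibre of $f-y^k$, compatibly with $t$. Vanishing paths for the Morsification can be moved off the finitely many values of $c$ which give a node outside $B$. The spheres attached to these paths therefore lie in $\Delta$, and so does their orbit under the group generated by their reflections. Up to the factors $\pm t^j$, this orbit consists of the spheres attached to all nodal degenerations in a versal unfolding of $f$. In particular it does not depend on the Morsification, and it is stable under the $A_i$.

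By Gabrielov's description of distinguished bases for a sum of singularities (\cite{Ga}, \cite[Chapter 2]{AGV}), the join $\delta_0$ is one of these spheres. Put $\delta_\alpha=\prod_{i\leq r}A_i^{\alpha_i}\delta_0$. Intersection numbers are the same in the Milnor fibre and in $Y$, so the formula follows from (\ref{form}) and (\ref{pham}).
\end{proof}

In what follows, a polynomial in fewer than $N$ variables is to be completed by adding the squares of the remaining variables.

\begin{proposition}\label{tailed}
Under the assumption (\ref{range}), the pair $(M,\Delta)$ is a vanishing system over $R$ and contains a tailed cycle.
\end{proposition}

\begin{proof}
Apply Lemma \ref{local} to $f=x_1^a+\dots+x_r^a$, where $(a,r)$ is $(5,2)$, $(4,3)$ or $(3,5)$ in the three cases of (\ref{range}). Take the following elements of $(\Z/a\Z)^r$, written as strings of digits.
\[\begin{array}{c|l|c}
(a,r)&\alpha_0,\ \alpha_1,\ \dots,\ \alpha_{\ell-1}&\beta\\ \hline
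(5,2)&00,\ 10,\ 21,\ 22,\ 33,\ 44&31\\
(4,3)&000,\ 011,\ 112,\ 222,\ 233,\ 330&100\\
(3,5)&00000,\ 11100,\ 12210,\ 12021,\ 22002&00101
\end{array}\]
Call two distinct elements adjacent if their difference is $\pm1_J$ for some $J$. Inspection shows the following for each row, with indices taken modulo $\ell$.
\begin{itemize}
\item Each difference $\alpha_{i+1}-\alpha_i$ has the form $1_{J_i}$, and no other pair of the $\alpha_i$ is adjacent.
\item The number of $i$ with $|J_i|$ even is $4$, $6$ and $0$ respectively.
\item The element $\beta$ is adjacent to exactly one $\alpha_i$, namely to $21$, $000$ and $00000$ respectively.
\end{itemize}
Put $c_i=\pm\delta_{\alpha_i}$, changing the sign from $i$ to $i+1$ exactly when $|J_i|$ is even. The number of changes is even, so this is consistent, and $\ip{c_i}{c_{i+1}}=-1$. The product of $\delta_\beta$ with $\sum c_i$ is $\pm1$, and we take $z=\pm\delta_\beta$. Finally, (\ref{pair}) and (\ref{orbit}) show that $\Delta$ is a single $\Gamma$-orbit.
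\end{proof}

\begin{lemma}\label{long}
Assume (\ref{range}). Let $e\in\{3,4,6\}$ divide $k$, let $\zeta$ be a primitive $e$-th root of unity, and let $m$ be the order of $(-1)^{N+1}\zeta$. Then $\Delta$ contains a chain of length $2m$.
\end{lemma}

\begin{proof}
If the germ of $f$ is equivalent to $x_1^a+x_2^2+\dots+x_N^2$, then Lemma \ref{local} gives the chain $\delta_0,\dots,\delta_{a-2}$, of length $a-1$. Since $e\mid d$, we have $d\neq5$. We use the following polynomials.
\[\begin{array}{l|l|c|c}
&f&a&2m\\ \hline
d\geq6&(x_2-x_1^3)^2+x_2^6&18&\leq12\\
d=4&x_3(x_2-x_1^3)+x_2^4&12&8\\
d=3,\ N=5&x_4(x_2-x_1^2)+x_5(x_3-x_2^2)+x_3^3&12&6\\
d=3,\ N\geq6&x_4(x_2-x_1^2)+x_5(x_3-x_2^2)+x_6^2+2x_6x_3^2&16&\leq12
\end{array}\]
To find $a$, take the expressions in parentheses as new coordinates, together with $x_6+x_3^2$ in the last row, and apply the splitting lemma. In every row $a-1\geq2m$.
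\end{proof}

\section{Proof of Theorems \ref{projective} and \ref{main}}\label{proofs}

\subsection{Proof of Theorem \ref{main}}

The algebra $R\otimes\Q$ is the product of the $e$-th cyclotomic fields $F_e$, over the divisors $e>1$ of $k$. Accordingly $V$ is an orthogonal sum of spaces $V_e$. The projection of $(M,\Delta)$ to $V_e$ is a vanishing system with a tailed cycle. Let $\Gamma_e$ be its group. The projection $v_e$ of $v$ is non-zero, because $\ip zv=1$. The matrix
\begin{equation}\label{minor}
\big(\ip{c_i}{c_{j+1}}\big)_{0\leq i,j\leq2}
\end{equation}
is triangular with diagonal entries $-1$, so $\dim V_e\geq3$.

\subsubsection{The factors with $e\geq3$}

By Lemma \ref{cycle}[3], the group $\Gamma_e$ contains an arithmetic subgroup of $Z(F_ev_e)$. In particular it is infinite, and Theorem \ref{dense} shows that $\Gamma_e\cap SU(V_e)$ is Zariski dense.

If $e\notin\{3,4,6\}$, the real subfield $K_e$ of $F_e$ is not $\Q$, and we apply Proposition \ref{criterion} with $I=F_ev_e$. If $e\in\{3,4,6\}$, we apply it with the plane $I$ given by Lemmas \ref{long} and \ref{chain}. In both cases $SU(V_e)$ has higher rank, and $\Gamma_e$ contains an arithmetic subgroup of it. The determinant of an integral isometry of $V_e$ is a root of unity in $F_e$. So $\Gamma_e$ has finite index in the integral unitary group.

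\subsubsection{The factor with $e=2$}

If $N$ is odd, then $\la=1$ and Theorem \ref{ej}[1] applies. If $N$ is even, then $\la=-1$. Use Lemma \ref{local} with $x_1^4+x_2^5$ if $d\geq6$, and with $x_1^3+x_2^3+x_3^4$ if $d=4$. The $\delta_\alpha$ with $0\leq\alpha_i\leq a_i-2$ have the Gram matrix of a distinguished basis \cite{Ga}, so Theorem \ref{ej}[2] applies. In both cases $\Gamma_2$ is arithmetic, in a group of $\Q$-rank at least two.

\subsubsection{The product}

Let $e\geq3$. Choose $b\in R$ whose image is a positive integer in $F_e$ and zero in the other fields. Then $E(v,0,b+\la\bar b)\in\Gamma$ is a non-trivial unipotent element on $V_e$, and is trivial on the other summands. So the elements of $\Gamma$ which are trivial on the other summands form an infinite normal subgroup of $\Gamma_e$. By Theorem \ref{generators}[2], this subgroup has finite index.

Thus $\Gamma$ contains an arithmetic subgroup of $\prod_{e\geq3}SU(V_e)$. If $k$ is even, it also projects onto an arithmetic group in the one remaining factor. Hence it has finite index in $U(M)$. \qed

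\subsection{Proof of Theorem \ref{projective}}

The primitive lattice and $M$ are commensurable, so Theorem \ref{main} covers the range (\ref{range}). If $d=2$, then $Y$ is a quadric and $\dim V\leq1$. If $(N,d,k)$ is $(2,3,3)$ or $(2,4,2)$, then $Y$ is a del Pezzo surface and $V$ is definite. In these cases the full isometry group is finite.

There remain $(2,4,4)$, $(3,3,3)$ and $(4,3,3)$. In the first of these $V_2$ is definite, so in each case only $V_k$ matters. By \cite{Ko}, \cite{ACT1} and \cite{ACT2,LS} respectively, the period map of $V_k$ identifies the moduli space of branch divisors with a Zariski open subset of the arithmetic ball quotient attached to $V_k$. The monodromy group therefore has finite index. \qed

\section{Vanishing systems over finite rings}\label{finite}

In this section $A$ is a finite ring generated by $\la$, and $J$ is its radical.

\begin{lemma}\label{isotropic}
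Let $P$ be a finite $A$-module with a form and a quadratic form $Q$. Suppose that $P$ contains $w_0,\dots,w_3$ such that the matrix $(\ip{w_i}{w_{j+1}})_{0\leq i,j\leq2}$ is invertible. Let $\phi:P\to A$ be linear with image $fA$, where $f$ is an idempotent. Then there is $p\in P$ with $Q(p)=0$ and $\phi(p)=f$.
\end{lemma}

\begin{proof}
The involution permutes the local factors of $A$, and we may treat each orbit separately. We may also assume that $f\neq0$.

\smallskip
Case 1: $A$ is local, so that $f=1$. The form on $P/JP$ has rank at least three over the finite field $A/J$. There are three possibilities.
\begin{itemize}
\item The involution on $A/J$ is non-trivial. Then a multiple of the form is Hermitian, and $Q$ vanishes on its isotropic vectors.
\item The involution is trivial and $\la=-1$. Then $Q$ is an ordinary quadratic form with the given polar form.
\item The involution is trivial and $\la=1\neq-1$. Then $Q=0$.
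\end{itemize}
In each case there is $w\in P/JP$, outside the radical of the form, with $Q(w)=0$. If $\ip wx=1$ and $a\in Q(x)$, then $Q(x-aw)=0$. These vectors $x-aw$, together with $w$, span $P/JP$ and lie outside the radical. So $\phi$ is non-zero on one of them.

Lift that vector to $p\in P$. Then $Q(p)$ has a representative $a\in J$, and there is $p'$ with $\ip{p'}p=1$. We have $Q(p-ap')=a\bar aQ(p')$, which has a representative in $J^2$. Repeating this step, we reach $Q(p)=0$ without changing $p$ modulo $J$. We then divide $p$ by the unit $\phi(p)$.

\smallskip
Case 2: $1=\varepsilon+\bar\varepsilon$, where $\varepsilon$ is a primitive idempotent. If $a=\la\bar a$, then $a=\varepsilon a+\la\overline{\varepsilon a}$. So $Q(x)=0$ whenever $\ip xx=0$. The modules $\varepsilon P$ and $\bar\varepsilon P$ are totally isotropic, which settles the cases $f=\varepsilon$ and $f=\bar\varepsilon$.

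Let $f=1$. The vectors $x\in\varepsilon P$ with $\phi(x)=\varepsilon$ generate $\varepsilon P$. Modulo $J$, the corresponding functionals $\ip\cdot x$ on $\bar\varepsilon P$ span a space of dimension at least three. So we can choose such an $x$ for which $\ip\cdot x$ and $\phi$ are linearly independent on $\bar\varepsilon P$ modulo $J$. By Nakayama's lemma there is $x'\in\bar\varepsilon P$ with $\ip{x'}x=0$ and $\phi(x')=\bar\varepsilon$. Take $p=x+x'$.
\end{proof}

\begin{proposition}\label{finiteprop}
Let $(M,\Delta)$ be a finite vanishing system over $A$ which contains a tailed cycle. Let $Q$ be a quadratic form on $M$ which equals $1$ on $\Delta$. Then every root $\rho$ with $Q(\rho)=1$ lies in $\Delta$.
\end{proposition}

\begin{proof}
Step 1. The reflections $T_\delta$ preserve $Q$, and $Q(v)=\ell-\ell=0$. The Gram matrix of $v,z$ is invertible. So $M=(Av\oplus Az)\oplus M_1$, where $M_1$ is the orthogonal complement, and $v^\perp=Av\oplus M_1$. Write
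\[P(v)=Av\oplus P\quad(P\subset M_1),\qquad M_0=Av\oplus Az\oplus P .\]
By Lemma \ref{cycle}[2], the components $w_i\in M_1$ of the $c_i$ lie in $P$. They have the same Gram matrix as the $c_i$. By (\ref{minor}), Lemma \ref{isotropic} applies to $P$.

For $w\in M_1$ and $a\in A$ we have
\begin{equation}\label{qz}
Q(z+w+\la^{-1}av)=1+Q(w)-a .
\end{equation}
When $E(v,w,a)$ is defined, it sends $z$ to $z+w+\la^{-1}av$. So it can lie in $\Gamma$ only if $a\in Q(w)$. By Lemma \ref{cycle}[3], $\Gamma$ therefore contains $E(v,w,a)$ for all $w\in P$ and all $a\in Q(w)$. Conjugating by $T_z$, we see that it also contains the elements $E(v',w,a)$, where $v'=T_zv=v+\la z$. Let $\Gamma_0$ be the group generated by these two families. It preserves $M_0$ and acts trivially on $M/M_0$.

\smallskip
Step 2. Let $y\in M$ satisfy $\ip{M_0}y=fA$, with $f$ idempotent. We claim that for any $s\in fA$ there are $y'\in\Gamma_0y$ and $p\in P$ such that
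\[\ip p{y'}=f,\qquad\ip v{y'}=s .\]
The ideal $\ip{M_0}y$ does not change as $y$ moves in its $\Gamma_0$-orbit. Suppose that a maximal ideal $\mathfrak m$ contains $\ip Py$ but not $f$. Then $\ip uy\notin\mathfrak m$ for $u=v$ or for $u=v'$. Let $\varepsilon$ be the primitive idempotent outside $\mathfrak m$, and apply an element $E(u,\bar\varepsilon w_1,a)\in\Gamma_0$ to $y$. For $x\in P$, this adds
\[-\la^{-1}\varepsilon\ip uy\ip x{w_1}\]
to $\ip xy$. Afterwards $\ip{w_0}y\notin\mathfrak m$, while $\ip xy$ is unchanged modulo every other maximal ideal. After finitely many such moves we have $\ip Py=fA$.

By Lemma \ref{isotropic} there is $p\in P$ with $Q(p)=0$ and $\ip py=f$. The element $E(v',rp,0)$ leaves $\ip py$ unchanged and adds $rf$ to $\ip vy$. This proves the claim.

\smallskip
Step 3. If $y\in\Delta$ and $\ip{M_0}y=fA$ with $f$ idempotent, then $fy\in M_0$. Indeed, take $s=0$ in Step 2. Then $y'\in\Delta\cap v^\perp$, and Lemma \ref{cycle}[1] gives $fy'\in P(v)\subset M_0$. Moreover $y'\equiv y$ modulo $M_0$.

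\smallskip
Step 4. The proposition holds if $M_0=M$. In that case $\ip{M_0}\rho=A$, so by Step 2 we may assume that $\ip\rho v=1$. Then $\rho=z+w+\la^{-1}av$ for some $w\in P$ and $a\in A$. By (\ref{qz}) we have $a\in Q(w)$. Hence $\rho=E(v,w,a)z\in\Delta$.

\smallskip
Step 5. It remains to show that $M_0=M$. Suppose first that $J=0$. Every ideal is then generated by an idempotent, so Step 3 shows that $T_yM_0\subset M_0$ for all $y\in\Delta$. Thus $M_0$ contains $\Gamma z=\Delta$, and $M_0=M$. This proves the proposition when $J=0$.

In general, let $w\in M_1$ and $a\in Q(w)$. By the proposition for $M/JM$, there is $y\in\Delta$ congruent to $z+w+\la^{-1}av$ modulo $JM$. Then $\ip vy$ is a unit, so $y\in M_0$ by Step 3. Hence $M=M_0+JM$, and Nakayama's lemma gives $M=M_0$.
\end{proof}

\section{Proof of Theorem \ref{exact}}\label{proofexact}

Since $\ip{c_0}{c_1}=-1$ and $\Delta$ is a single orbit, every vanishing cycle is a root. We must prove the converse.

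\subsection{The quadratic form}

Let $\iota$ be the additive involution $a\mapsto\la\bar a$ of $R$, and $\Lambda^+$ its group of fixed points. We first compute $\Lambda^+/\Lambda$.

If $k$ is odd, then $s=-(t+\dots+t^{(k-1)/2})$ satisfies $s+\bar s=1$. Each $a\in\Lambda^+$ equals $sa+\iota(sa)$, so $\Lambda^+=\Lambda$. If $k$ is even, the formula $\iota(t^j)=(-1)^Nt^{1-j}$ makes $\Z[t]/(t^k-1)$ a free module over the group ring of $\{1,\iota\}$. The kernel of its map onto $R$ is $\Z$, on which $\iota$ acts by $(-1)^N$. Hence
\[\Lambda^+/\Lambda=\widehat H^0(\Z/2\Z,R)\cong H^1(\Z/2\Z,\Z),\]
which is trivial for $N$ even and has order two for $N$ odd.

Let $\mathcal F$ be the free $R$-module on the set $\Delta$, with the form pulled back from $M$. It has a unique quadratic form which equals $1$ on the basis, namely
\[Q\Big(\sum r_i\delta_i\Big)=\sum r_i\bar r_i+\sum_{i<j}r_i\bar r_j\ip{\delta_i}{\delta_j}.\]
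On the kernel $\mathcal N$ of $\mathcal F\to M$, the map $Q$ is additive, with values in $\Lambda^+/\Lambda$. Its kernel $\mathcal N_0\subset\mathcal N$ is a submodule, and $Q$ descends to $\widetilde M=\mathcal F/\mathcal N_0$. Each fibre of $\widetilde M\to M$ contains at most one vector with $Q=1$. Since the reflections preserve $Q$, it follows that the lifts of the vanishing cycles with $Q=1$ form a vanishing system in $\widetilde M$. This system contains a tailed cycle.

Any lift of a root has $Q\in1+\Lambda^+/\Lambda$. In case [1] of the theorem, every root therefore has a lift with $Q=1$. The same is true in case [2] if $\mathcal N_0\neq\mathcal N$. Finally, $\mathcal N_0=\mathcal N$ exactly when $M$ itself carries a quadratic form equal to $1$ on $\Delta$. So parts [1] and [2] reduce to the following statement: {\it a root $\rho\in M$ which has a lift with $Q=1$ lies in $\Delta$.}

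Fix such a $\rho$. Proposition \ref{finiteprop}, applied to $\widetilde M/n\widetilde M$, shows that
\begin{equation}\label{approx}
\rho\in\Delta+nM\qquad\text{for every }n\geq1 .
\end{equation}

\subsection{Proof of parts [1] and [2]}

Put $G_e=SU(V_e)$ for $e\geq3$, and let $G_2$ be $Sp(V_2)$ or $Spin(V_2)$ according as $N$ is odd or even. Let $G$ be the product of the restrictions of scalars of the $G_e$ to $\Q$, and let $\Gamma'\subset G(\Q)$ be the inverse image of $\Gamma$. By Theorem \ref{main}, $\Gamma'$ is arithmetic.

We saw in Section \ref{proofs} that each $G_e$ is isotropic and of higher rank. Its real forms are $SU(p,q)$ with $p,q\geq1$, or $Sp_{2g}(\mathbb R)$, or $Spin(p,q)$ with $p,q\geq2$ and $p+q\geq12$. None of these is simply connected, so Theorem \ref{csp} applies. Together with strong approximation \cite[\S7.4]{PlR}, it shows that the closure $\mathcal K$ of $\Gamma'$ in the finite adelic group $G(\mathbb A_f)$ is compact and open, and that $\mathcal K\cap G(\Q)=\Gamma'$.

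The generators of $\Gamma$ are conjugate to one another, so $\Gamma=[\Gamma,\Gamma]\cdot\langle T_{c_2}\rangle$. The reflection $T_{c_2}$ fixes $c_0$. Commutators have trivial determinant and spinor norm, so $[\Gamma,\Gamma]$ lies in the image of $\Gamma'$. Therefore $\Delta=\Gamma'c_0$. By (\ref{approx}) and compactness, there is $\kappa\in\mathcal K$ with $\kappa c_0=\rho$.

There is also $g\in G(\Q)$ with $gc_0=\rho$. In a symplectic factor this holds because both vectors are non-zero. In the other factors we use Witt's theorem, and correct the determinant and the spinor norm on $c_0^\perp$. The correction is possible since $c_0^\perp$ is non-degenerate and contains the isotropic vector $v_e$.

Let $H$ be the stabiliser of $c_0$ in $G$. Its factors are the isotropic groups $SU(c_0^\perp)$ and $Spin(c_0^\perp)$, or a semi-direct product of a symplectic group with a unipotent group. So $H$ satisfies strong approximation:
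\[H(\mathbb A_f)=H(\Q)\cdot(H(\mathbb A_f)\cap\mathcal K).\]
Write $g^{-1}\kappa=h\kappa'$ accordingly. Then $gh\in\mathcal K\cap G(\Q)=\Gamma'$, and $\rho=ghc_0$ lies in $\Delta$.

\subsection{Proof of part [3]}

Take $Y$ to be $y^k=x_1^d+\dots+x_N^d-cx_0^d$ with $c$ small and non-zero, and let $Y_\infty$ be the smooth divisor $x_0=0$. By weighted homogeneity, $Y\setminus Y_\infty$ retracts onto the Milnor fibre of $\sum x_i^d-y^k$. By Pham's theorem and the proof of Lemma \ref{local}, the image of its $N$-th homology in $V$ lies in $M$. Consider the exact sequence, with integral coefficients,
\[H_N(Y\setminus Y_\infty)\to H_N(Y)\to H_{N-2}(Y_\infty).\]
Let $D$ be the branch divisor. The Lefschetz theorem for $Y_\infty\subset Y$, $D\subset Y$ and $D\subset\PP^N$ shows that $H_{N-2}(Y_\infty)\to H_{N-2}(\PP^N)$ is an isomorphism. Under this identification, the second map of the sequence is projection to $\PP^N$ followed by intersection with a hyperplane. It therefore vanishes on primitive classes, and so these lie in $M$. Conversely, every vanishing cycle is primitive. \qed

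\end{document}
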